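\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\om}{\omega}
\newcommand{\Th}{\Theta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\ti}{\tilde}
\newcommand{\ddc}{dd^c}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}

\title{\sc uniqueness of complete k\"ahler--ricci flows\\ from positive currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip 6pt
\parindent 0pt
\maketitle

\begin{abstract}
Topping and Yin proved that a complete Ricci flow on a Riemann surface is determined by its initial nonatomic Radon measure. We prove that on every complex manifold, of any dimension, a complete K\"ahler--Ricci flow is determined by its initial closed positive current. Nothing is assumed about curvature, growth or singularities. We also construct the flow from every current on a bounded pseudoconvex domain, and we solve the problem on surfaces for all Radon measures, atoms included, with the optimal existence time.
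\end{abstract}

\section{Introduction}

Let $M$ be a connected complex manifold of complex dimension $n$, compact or not. We study K\"ahler forms $\om(t)$ that solve the K\"ahler--Ricci flow
\begin{equation}\label{KRF}
\frac{\partial\om}{\partial t}=-\Ric(\om)=\ddc\log\det\om,\qquad \ddc:=i\partial\bar\partial .
\end{equation}
Here $\det\om=\det(g_{j\bar k})$ if $\om=ig_{j\bar k}dz^j\wedge d\bar z^k$ in a chart. The associated Riemannian metrics form a Ricci flow run at half speed. The natural rough initial data are the closed positive $(1,1)$-currents. When $n=1$, the form $\om$ is the area form and these currents are the Radon measures.

On compact manifolds, flows from currents with zero Lelong numbers were constructed by Guedj and Zeriahi \cite{GZ} and shown to be unique by Di Nezza and Lu \cite{DL}. On noncompact manifolds one must also decide what happens at infinity, and for $n=1$ it is enough to ask that the flow be complete at positive times. This was proved for smooth data by Giesen and Topping \cite{GT,T}. For nonatomic Radon measures attained weakly, Topping and Yin proved existence in \cite{TY3} and uniqueness in \cite[Theorem 1.1]{TY4}. Peachey and Topping \cite{PT} showed that every complete flow on a surface arises in this way.

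The introduction of \cite{TY4} records the conjecture that, in any dimension, two complete Ricci flows with the same smooth initial metric agree. This is known under curvature bounds on the flows \cite{CZ,Kot,Lee}. Results with no assumption on the flows beyond completeness go back to B.-L.~Chen \cite{Chen}. Huang and Peng \cite{HP2} recently obtained one for complete initial metrics with Ricci curvature bounded below and positive injectivity radius.

The closest result for \eqref{KRF} is also due to Huang and Peng \cite{HP1}, and covers certain Chern--Ricci flows too. It gives uniqueness up to time $s$ for smooth initial data $\om_0$, provided there is a complete reference metric $\hat\om$ with Ricci curvature bounded below such that $\om_0\le C\hat\om$ and $\om_0-s\Ric(\hat\om)+\ddc u\ge c\,\hat\om$ for some bounded $u$ and $c>0$. The preprint \cite{X} also considers flows from currents on noncompact manifolds, including products of Riemann surfaces. We have seen only excerpts of it and cannot compare results in detail.

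In this paper we prove uniqueness for \eqref{KRF} with no hypothesis on the manifold or on the data. Atoms, and more generally positive Lelong numbers, cannot be attained by a smooth complete flow. They persist for a while as cusps, as found by V\'azquez \cite{V} in the plane and by Di Nezza, Guedj and Lu \cite{DGL1,DGL2} on compact manifolds. The following definition allows for this.

\begin{defn}\label{flow_def}
Let $\Th$ be a closed positive $(1,1)$-current on $M$. A \emph{flow from $\Th$} on $(0,T)$ is a smooth solution $\om$ of \eqref{KRF} on an open set $\cM\subset M\times(0,T)$ with the following properties. The time slices $M_t$ of $\cM$ increase with $t$ and have full Lebesgue measure in $M$. In each chart $U$ we have $\log\det\om\in L^1_{loc}(U\times[0,T))$. For each $t$, the current
\[
\Th_t:=\Th+\ddc\int_0^t\log\det\om(s)\,ds
\]
is positive and equals $\om(t)$ on $M_t$. The flow is \emph{complete} if each component of $(M_t,\om(t))$ is complete for every $t\in(0,T)$.
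\end{defn}

If $\Th=\ddc\phi_0$ near $x$, with $\phi_0$ plurisubharmonic (psh), then the \emph{Arnold multiplicity} of $\Th$, or of $\phi_0$, is
\[
\la(\Th,x):=\inf\{t>0: e^{-\phi_0/t}\text{ is integrable near }x\}.
\]
By Skoda's theorem, $\nu/n\le\la(\Th,x)\le\nu$, where $\nu=\liminf_{z\to x}\phi_0(z)/\log|z-x|^2$ is the Lelong number. See \cite{GZbook} for this and for the other pluripotential theory that we use.

\begin{thm}[Main uniqueness theorem]\label{main_thm}
Let $M$ be any connected complex manifold.
\begin{enumerate}
\item[(1)] Let $\Th$ be any closed positive $(1,1)$-current on $M$. Two complete flows from $\Th$ have the same slices and the same metrics for as long as both are defined. The slices satisfy $M_t\subset\{\la(\Th,\cdot)<t\}$.
\item[(2)] Every smooth complete solution of \eqref{KRF} on $M\times(0,T)$ converges weakly, as $t\downarrow0$, to a closed positive current $\Th$ with zero Lelong numbers, and is a complete flow from $\Th$.
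\end{enumerate}
In particular, two smooth complete K\"ahler--Ricci flows on $M\times(0,T)$ with the same weak limit as $t\downarrow0$ coincide.
\end{thm}

This proves the conjecture above within the class of K\"ahler--Ricci flows, even when the initial metric is incomplete or is only attained weakly.

Existence cannot be equally general. If $\C^2$ is blown up along a discrete sequence of points and the exceptional curves are given areas tending to zero, then there is no smooth flow, because each of these areas decreases at the rate $2\pi$. The next theorem gives one existence result for each of the three model geometries of \cite{TY4}.

\begin{thm}[Existence]\label{exist_thm}
Let $\Th$ be a closed positive $(1,1)$-current on $M$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $M$ has a normal covering by a bounded pseudoconvex domain in $\C^n$.
\item[(b)] $M$ has a normal covering by a pseudoconvex domain in $\C^n$ on which the lift of $\Th$ dominates a positive multiple of the Euclidean form.
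\item[(c)] $M$ is compact, and $\Th$ dominates a positive multiple of a K\"ahler form that is cohomologous to $\Th$.
\end{enumerate}
Then there is a complete flow from $\Th$ on some interval $(0,T)$, with slices $M_t=\{\la(\Th,\cdot)<t\}$. In cases (a) and (b) we can take $T=\infty$, and
\begin{equation}\label{decay}
\la(\Th_t,x)=(\la(\Th,x)-t)_+\qquad\text{for all }x\in M,\ t>0.
\end{equation}
\end{thm}

Thus, on a bounded pseudoconvex domain, the immortal smooth complete flows are in bijection with the closed positive currents having zero Lelong numbers. The zero current corresponds to $t\,\om_{KE}$, where $\om_{KE}$ is the K\"ahler--Einstein metric of Cheng--Yau and Mok--Yau \cite{CY,MY}. Instantaneously complete flows from smooth data, in the presence of a suitable complete reference metric, were constructed earlier in \cite{GLS,HLT}.

Completeness and \eqref{decay} were conjectured in \cite{DGL2} for a twisted flow on compact manifolds, where Qin \cite{Q} has shown that \eqref{decay} can fail. Theorem \ref{exist_thm} concerns the untwisted flow and does not settle that conjecture.

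For $n=1$ we obtain a full answer. We write $\ti M$ for the universal cover, $\ti\mu$ for the lift of a measure $\mu$, and $\ti\mu_c$ for the nonatomic part of $\ti\mu$.

\begin{thm}[All Radon measures on surfaces]\label{surf_thm}
Let $\mu$ be any Radon measure on a connected surface $M$ with a conformal structure. If $\ti M$ is the disc, set $T=\infty$. Otherwise set
\[
V(t):=\ti\mu_c(\ti M)+\sum_{x\in\ti M}\min\{\ti\mu(\{x\}),2\pi t\}-2\pi\chi(\ti M)\,t,
\]
and let $T\in[0,\infty]$ be defined by $\{t>0:V(t)>0\}=(0,T)$. Then there is a complete flow from $\mu$ on $(0,T)$, with $M_t=\{x:\mu(\{x\})<2\pi t\}$ and
\begin{equation}\label{atoms}
\Th_t=\om(t)+\sum_{x\in M}(\mu(\{x\})-2\pi t)_+\,\delta_x .
\end{equation}
Every complete flow from $\mu$ is a restriction of this one to a time interval $(0,\ti T)$ with $\ti T\le T$. If $T<\infty$, then the lifted flow has area $V(t)$.
\end{thm}

The definition of $T$ makes sense because $V$ is either identically $+\infty$, or concave with $V(0+)\ge0$. For nonatomic $\mu$, halving the time variable gives \cite[Theorem 1.1]{TY4}. On compact surfaces, existence of a complete flow satisfying \eqref{atoms} is proved for the twisted flow in \cite[Theorem A]{DGL2}.

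Uniqueness comes from the following time-integrated analogue of the maximally stretched property of \cite{GT,TY4}.

\begin{thm}[Ordered currents give ordered potentials]\label{order_thm}
Let $\om$ be a complete flow from $\Th$, and let $\ti\om$ be any flow, possibly incomplete, from a current $\ti\Th\le\Th$. For every $t$ at which both are defined,
\[
\int_0^t\log\frac{\ti\om(s)^n}{\om(s)^n}\,ds\le0\qquad\text{almost everywhere on }M.
\]
\end{thm}

Section \ref{comp_sect} proves a comparison principle that contains Theorem \ref{order_thm}, and Section \ref{constr_sect} constructs complete flows as limits of smooth ones. The theorems above are deduced in Section \ref{proof_sect}. Theorem \ref{main_thm} needs only Sections \ref{comp_sect} and \ref{uniq_sect}. We stress that the Riemannian conjecture remains open. In particular, we do not show that every complete Ricci flow with K\"ahler initial data stays K\"ahler.

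\section{Maximality of complete flows}\label{comp_sect}

We write $\Delta=\tr_\om\ddc$, $\Box=\partial_t-\Delta$, $|\nabla f|^2=g^{j\bar k}f_j\overline{f_k}$ and $R=\tr_\om\Ric$. In a chart, $\beta=\ddc|z|^2$ is the Euclidean form.

Let $\om$ be a flow from $\Th$ on $(0,T)$, and let $\ti\om$ be a flow from $\ti\Th\le\Th$ on $(0,\ti T)$. On a coordinate ball where $\Th=\ddc\phi_0$, the \emph{potentials} $\phi(t)$ and $\psi(s)$ are the psh representatives of
\[
\phi_0+\int_0^t\log\det\om\qquad\text{and}\qquad\phi_0+\int_0^s\log\det\ti\om .
\]
Thus $\ddc\phi(t)=\Th_t$ and $\ddc\psi(s)=\ti\Th_s+\Th-\ti\Th$. Both potentials are continuous in time with values in $L^1_{loc}$. Their spatial mollifications are therefore jointly continuous, and decrease to them. Hence $\phi$ and $\psi$ are upper semicontinuous in space-time, up to and including time zero. On $\cM$ the function $\phi$ is smooth, and
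\begin{equation}\label{pot_eq}
\dot\phi=\log\det\om,\qquad\ddot\phi=-R,\qquad\Box\phi=\dot\phi-n,\qquad\Box\dot\phi=0.
\end{equation}

We compare $\psi$ at time $s$ with the tangent line to $\phi$ at a \emph{different} time $t$. For $(x,t)\in\cM$ and $s\in[0,\ti T)$, set
\[
H(x,s,t):=\psi(x,s)-\phi(x,t)-(s-t)\dot\phi(x,t).
\]
A change of chart or of $\phi_0$ adds $p+s\ell$, $p+t\ell$ and $\ell$ to $\psi$, $\phi$ and $\dot\phi$ respectively, with $p$ and $\ell$ pluriharmonic. So $H$ is globally defined, and it is upper semicontinuous.

\begin{thm}[Two-time comparison]\label{comp_thm}
If $\om$ is complete, then for all $(x,t)\in\cM$ and $s\in(0,\ti T)$,
\[
H(x,s,t)\le n\Big(s\log\frac st-s+t\Big).
\]
\end{thm}

Equality holds when both flows are $t\,\om_{KE}$. Doubling the time variable is a familiar device for viscosity solutions, cf.\ \cite{EGZ}. Its purpose here is as follows. For smooth flows from the same data,
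\[
\Box H=n-\tr_{\om(t)}\ti\om(s)\le n-ne^{\partial_sH/n}.
\]
The exponential term allows barriers that blow up at the edge of a cutoff function, so that no growth condition is needed.

The cutoff functions come from Perelman's distance estimate. The next two lemmas adapt the localisation argument of Chen \cite{Chen}, which is also used in \cite{HP1}.

\begin{lem}[Cutoff functions]\label{cutoff_lem}
Let $\om$ solve \eqref{KRF} on an open set $\cM\subset M\times(0,T)$ whose slices are dense, increasing and complete. Let $(x_1,b)\in\cM$, $a\in(0,b)$ and $\ep>0$. There is a continuous function $\eta:M\times[a,b]\to[0,1]$, with compact support in $\cM$ and $\eta(x_1,b)=1$, that has the following property. Near each point where $\eta>0$ there is a smooth function $\ti\eta\le\eta$ such that, at that point,
\[
\ti\eta=\eta,\qquad\Box\ti\eta\le\ep,\qquad|\nabla\ti\eta|^2\le\ep\eta .
\]
\end{lem}

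\begin{proof}
Choose $p\in M_a$ in the component of $M_b$ that contains $x_1$. For $t\in[a,b]$, let $d(x,t)$ be the distance from $p$ to $x$ in $(M_t,\om(t))$, with $d=\infty$ outside the component of $p$.

Fix $t_*\in[a,b]$ and $A>0$. The closed ball about $p$ of radius $A+2$ at time $t_*$ is compact. It therefore lies in $M_t$ for $t$ near $t_*$, and on it $\om(t)\to\om(t_*)$ uniformly. Hence, for $t$ near $t_*$, the set $\{d(\cdot,t)\le A\}$ lies in the ball of radius $A+1$ at time $t_*$, and on this ball $d(\cdot,t)\to d(\cdot,t_*)$ uniformly. It follows that $\min\{d,A\}$ is continuous on $M\times[a,b]$ and that $\{d\le A\}$ is a compact subset of $\cM$.

In particular, the Ricci curvature is bounded on $\{d\le1\}$. By \cite[Lemma 8.3(a)]{P} there is then a constant $C_0$ such that $\Box d\ge-C_0$ in the barrier sense wherever $1<d<\infty$. That is, near each such point there is a smooth $\ti d\ge d$ with $\ti d=d$, $|\nabla\ti d|\le1$ and $\Box\ti d\ge-C_0$ at the point. (The function $\ti d$ is the $\om(t)$-length of a variation of a minimising geodesic, with variation fields that are parallel beyond distance $1$ from $p$. On that part of the geodesic, the Ricci terms in $\partial_t\ti d$ and $\Delta\ti d$ cancel.)

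Take a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$. For $A>1+d(x_1,b)$, set $\eta=\zeta(d/A)^2$. At points where $d<A$ we use $\ti\eta=1$, and elsewhere we use $\ti\eta=\zeta(\ti d/A)^2$. Then $\Box\ti\eta\le C/A$ and $|\nabla\ti\eta|^2\le C\eta/A^2$ with $C$ independent of $A$, so it suffices to take $A$ large.
\end{proof}

\begin{lem}\label{quad_lem}
In the setting of Lemma \ref{cutoff_lem}, let $Q$ be smooth on $\cM$, and let $c>0$ and $C_1,L\ge0$. Suppose that for $t\in[a,b]$,
\[
\Box Q\le-cQ^2+C_1Q^{1/2}|\nabla Q|\qquad\text{wherever }Q>L.
\]
Then $Q\le\max\{L,\frac1{c(t-a)}\}$ for $t\in(a,b]$.
\end{lem}

\begin{proof}
It suffices to bound $Q(x_1,b)$, which we may assume is positive. Let $F$ be the maximum of $(t-a)\eta Q$. If $Q\le L$ at a maximum point, then $F\le(b-a)L$. Otherwise, at that point we have $\nabla Q=-Q\nabla\ti\eta/\eta$ and
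\[
0\le\Box\big((t-a)\ti\eta Q\big)\le\eta Q+(t-a)\big[-c\eta Q^2+C_1Q^{3/2}(\ep\eta)^{1/2}+3\ep Q\big].
\]
Dividing by $Q$ gives $cF\le1+C_1(\ep(b-a)F)^{1/2}+3\ep(b-a)$. Since $(b-a)Q(x_1,b)\le F$, we conclude by letting $\ep\downarrow0$.
\end{proof}

We have $\Box R=|\Ric|^2\ge R^2/n$. Taking $Q=-R$ and letting $a\downarrow0$ therefore gives Chen's estimate
\begin{equation}\label{chen}
R\ge-n/t,\qquad\text{that is,}\qquad t^{-n}\det\om(t)\text{ is nonincreasing in }t.
\end{equation}
For a complete flow from $\Th$, this yields the inequality, familiar from the compact theory \cite{TZ,GZ},
\begin{equation}\label{tangent}
(t-r)\dot\phi(t)\le\phi(t)-\phi(r)+n(t-r)\qquad\text{on }M_t,\text{ for }0\le r<t.
\end{equation}
Indeed, on the set $\bigcap_{s>0}M_s$, which has full measure, we may integrate $\dot\phi(t)-\dot\phi(s)\le n\log(t/s)$ over $s\in(r,t)$. This gives \eqref{tangent} almost everywhere. It then holds everywhere on $M_t$, because $\phi(r)$ is psh and the other terms are continuous there.

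The potential $\psi$ may be singular, so we need to know that it is a viscosity subsolution.

\begin{lem}\label{touch_lem}
Let $q$ be smooth near $(x_0,s_0)$, where $s_0\in(0,\ti T)$. Suppose that $\psi\le q$ nearby for $s\le s_0$, with equality at $(x_0,s_0)$. Then $\ddc q\ge0$ and $\det\ddc q\ge e^{\partial_sq}$ at $(x_0,s_0)$.
\end{lem}

\begin{proof}
Let $\psi_k$ be obtained by mollifying $\psi$ in space at scale $1/k$, and then in time at a scale so small that the function changes by at most $1/k$. The current $\ddc\psi(s)$ dominates $\ti\om(s)$, regarded as a form with integrable coefficients, and $\partial_s\psi=\log\det\ti\om$. By concavity of $\log\det$,
\[
\partial_s\psi_k\le\log\det\ddc\psi_k .
\]
Put $\hat q=q+|x-x_0|^4+(s-s_0)^2$. Let $(x_k,s_k)$ maximise $\psi_k-\hat q$ over a small closed cylinder $\{|x-x_0|\le\delta,\ s_0-\delta\le s\le s_0\}$. The maximum is at least $-1/k$. The spatial mollifications are continuous and decrease to $\psi$, so $\psi\ge\hat q$ at every limit point of $(x_k,s_k)$. Hence $(x_k,s_k)\to(x_0,s_0)$.

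For large $k$ we therefore have $0\le\ddc\psi_k\le\ddc\hat q$ and $\partial_s\hat q\le\partial_s\psi_k$ at $(x_k,s_k)$. So $\det\ddc\hat q\ge e^{\partial_s\hat q}$ there, and we let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp_thm}]
Fix $(x_1,b)\in\cM$, $S\in(0,\ti T)$, $a\in(0,b)$ and $\theta\in(0,1)$. Choose $\ep>0$ with $\theta(1+2\ep(b-a))<1$. Take $\eta$ from Lemma \ref{cutoff_lem} and set $\tau:=\theta(t-a)\eta$. On the compact set where $(x,t)\in\operatorname{supp}\eta$ and $s\in[0,S]$, consider
\[
D:=H-n\Big(s\log\frac s\tau-s+t\Big).
\]
We interpret $s\log(s/\tau)$ as $0$ if $s=0$, and as $+\infty$ if $s>0=\tau$. With this convention it is lower semicontinuous, so $D$ is upper semicontinuous.

\textbf{Claim:} $D\le0$.

\emph{Proof of Claim.} Suppose not. Then $D$ attains a positive maximum at some $(x_0,s_0,t_0)$. By \eqref{tangent} with $r=0$,
\[
H(x,0,t)=\phi_0-\phi(t)+t\dot\phi(t)\le nt,
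\]
so $s_0>0$. Consequently $\tau(x_0,t_0)>0$, and in particular $t_0>a$. Let $\ti\eta$ be the lower barrier at $(x_0,t_0)$, and put $\ti\tau=\theta(t-a)\ti\eta$. In a chart around $x_0$, define the smooth function
\[
q(x,s,t):=\phi(x,t)+(s-t)\dot\phi(x,t)+n\Big(s\log\frac s{\ti\tau}-s+t\Big)+\max D .
\]
Near $(x_0,s_0,t_0)$, for $s\le s_0$ and $t\le t_0$, we have $\psi(x,s)\le q(x,s,t)$, with equality at $(x_0,s_0,t_0)$. All derivatives below are evaluated at this point.

Freezing $(x,s)$ gives $\partial_tq\le0$. Freezing $t$, Lemma \ref{touch_lem} and the arithmetic--geometric mean inequality give
\[
\Delta q\ge n\Big(\frac{\det\ddc q}{\det\om}\Big)^{1/n}\ge n\exp\Big(\frac{\partial_sq-\dot\phi}n\Big)=\frac{ns}\tau .
\]
Hence $\Box q\le-ns/\tau$. On the other hand, $\Box(\phi+(s-t)\dot\phi)=-n$ by \eqref{pot_eq}, so
\[
\Box q=-ns\,\Box\log\ti\tau=-\frac{ns}\tau\Big(\Box\ti\tau+\frac{|\nabla\ti\tau|^2}\tau\Big)\ge-\frac{ns}\tau\,\theta\big(1+2\ep(b-a)\big)>-\frac{ns}\tau .
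\]
This contradiction proves the Claim.

At $(x_1,S,b)$ the Claim reads $H\le n\big(S\log\frac S{\theta(b-a)}-S+b\big)$. It remains to let $\theta\uparrow1$ and $a\downarrow0$.
\end{proof}

We end the section with two lemmas that relate a flow to its initial data. The first plays the role of the local area estimates in \cite{TY3,PT}.

\begin{lem}[Local mass bound]\label{mass_lem}
Let $\om$ be a smooth solution of \eqref{KRF} on $B_3\times(0,b]$, where $B_3\subset\C^n$, with $\det\om(t)\ge ct^n$ for some $c>0$. Suppose that $\int_{B_3}\tr_\beta\om(t)\le L$ for one value of $t$. Then, with $C=C(n,b,c,L)$ and for all $t\in(0,b]$,
\[
|\log\det\om|\le C\big(1+|\log t|+(\tr_\beta\om)^{1/2}\big)\qquad\text{and}\qquad\int_{B_2}\tr_\beta\om(t)\le C.
\]
\end{lem}

\begin{proof}
The first bound follows from $ct^n\le\det\om\le(\tr_\beta\om)^n$. Take $\zeta\in C_c^\infty(B_3,[0,1])$ equal to $1$ on $B_2$, and set $m(t)=\int\zeta^4\tr_\beta\om(t)$. Since $|\Delta_\beta\zeta^4|\le C\zeta^2$, the first bound and Cauchy--Schwarz give
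\[
|m'|=\Big|\int\Delta_\beta(\zeta^4)\log\det\om\Big|\le C(1+|\log t|+m^{1/2})\le C(1+|\log t|)(1+m).
\]
Gronwall's inequality, used in both time directions, bounds $m$.
\end{proof}

\begin{lem}[Singularities persist]\label{persist_lem}
Every flow from $\Th$ with $R\ge-n/t$ satisfies
\[
\la(\Th_t,x)\ge\la(\Th,x)-t\qquad\text{and}\qquad M_t\subset\{\la(\Th,\cdot)<t\}.
\]
\end{lem}

The first inequality is proved for the maximal twisted flow on compact manifolds, by another method, in \cite[Theorem B]{DGL2}.

\begin{proof}
Work on a small ball about $x$, and subtract a constant so that $\phi\le0$ there up to time $t$. For $\ep>0$, the functions $e^{\ep\phi(s)}$ are psh with values in $[0,1]$, and $\ddc e^{\ep\phi(s)}\ge\ep e^{\ep\phi(s)}\om(s)$ on $M_s$. The Chern--Levine--Nirenberg inequality gives $\int_Be^{n\ep\phi(s)}\det\om(s)\le C_\ep$ on a smaller ball $B$, uniformly in $s\le t$.

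At almost every point, $s\mapsto\phi(s)-ns\log s$ is concave on $[0,t]$. Hence $\frac1t\int_0^t\phi(s)\,ds\ge\frac12(\phi_0+\phi(t))-C$. Jensen's inequality now gives
\[
\exp\Big(\frac{\phi(t)-\phi_0}t+\frac{n\ep}2\big(\phi_0+\phi(t)\big)\Big)\le\frac Ct\int_0^te^{n\ep\phi(s)}\det\om(s)\,ds\in L^1(B).
\]
In other words, $e^{f_1-f_2}\in L^1(B)$ for $f_1=(\frac1t+\frac{n\ep}2)\phi(t)$ and $f_2=(\frac1t-\frac{n\ep}2)\phi_0$. For $\ell>\la(f_1,x)$, H\"older's inequality shows that
\[
e^{-f_2/(\ell+1)}=(e^{f_1-f_2})^{1/(\ell+1)}\,(e^{-f_1/\ell})^{\ell/(\ell+1)}
\]
is integrable near $x$. Thus $\la(f_2,x)\le\la(f_1,x)+1$, and letting $\ep\downarrow0$ proves the first assertion.

If $x\in M_t$, then $x\in M_r$ for some $r<t$, because $\cM$ is open. Then $\la(\Th_r,x)=0$, so $\la(\Th,x)\le r<t$.
\end{proof}

\section{Construction of complete flows from weak initial data}\label{constr_sect}

All of our flows will be obtained from the following theorem. In it, $(X,h)$ is either $(\C^n,\beta)$ or a compact K\"ahler manifold.

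\begin{thm}[Limits of smooth flows]\label{limit_thm}
Let $\Th$ be a closed positive $(1,1)$-current on a domain $M\subset X$. Let $N_j\subset X$ be domains such that each compact subset of $M$ lies in $N_j$ for all large $j$. Let $\om_j$ be smooth complete solutions of \eqref{KRF} on $N_j\times[0,T)$. Assume the following.
\begin{enumerate}
\item[(A)] Near each point of $M$ there are potentials $\phi_{j,0}$ of $\om_j(0)$ and $\phi_0$ of $\Th$ such that $\phi_{j,0}\to\phi_0$ in $L^1$, and $\phi_{j,0}\ge\phi_0-1$ for large $j$.
\item[(B)] For each compact $I\subset(0,T)$ there is $c>0$ such that $\om_j\ge ch$ on $N_j\times I$ for all $j$.
\end{enumerate}
Then a subsequence converges to a flow $\om$ from $\Th$ with slices $M_t=\{\la(\Th,\cdot)<t\}$. The convergence is locally smooth on $\cM$, and the potentials converge in $L^1_{loc}$ at each time. The functions $h^n/\om_j^n$ converge locally uniformly on $M\times(0,T)$ to a function $y$ that is positive exactly on $\cM$.

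If, for each $t$, the function $y(\cdot,t)$ tends to zero at every point of $\partial M\subset X$, then $\om$ is complete.
\end{thm}

The main ingredient is an estimate that does not involve the initial data. Its spatial part is a parabolic version of the gradient estimate that Mok and Yau \cite{MY} used to prove completeness. Its temporal part follows the method of Perelman and of Song and Tian \cite{ST} for bounding scalar curvature. The difference is that $w$ is not assumed to be bounded above.

\begin{lem}[Derivatives of the volume form]\label{deriv_lem}
Let $\om$ be a smooth complete solution of \eqref{KRF} on $N\times(0,T)$, where $N\subset X$ is a domain. Let $0<a<a'<b<T$, and suppose that $\om\ge ch$ on $N\times[a,b]$ for some $c>0$. Then $w:=1+\log(\om^n/(ch)^n)\ge1$ satisfies
\[
|\nabla w|^2+|\partial_tw|\le Cw^2\qquad\text{on }N\times[a',b],
\]
where $C$ depends only on $(X,h)$, $c$, $a$, $a'$ and $b$.
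\end{lem}

\begin{proof}
We have $\partial_tw=-R$ and $\ddc w=\Ric(h)-\Ric(\om)$. So $\kappa:=\Box w=-\tr_\om\Ric(h)$ is bounded, and $\Delta w=-R-\kappa\le C$ by \eqref{chen}.

Let $\sigma=\tr_\om h\le n/c$, and let $\Psi$ be the Hessian of the identity map $(N,\om)\to(X,h)$. The differential of this map is bounded, as are $\Rm(h)$ and $\nabla\Rm(h)$. The parabolic Schwarz lemma computation (see \cite{ST}) and direct differentiation therefore give
\[
\Box\sigma\le C-|\Psi|^2,\qquad|\nabla\sigma|+|\nabla\kappa|\le C(1+|\Psi|).
\]
We also use the Bochner formula for real functions along the flow,
\[
\Box|\nabla f|^2=-|\nabla\nabla f|^2-|\ddc f|^2+2\operatorname{Re}\langle\nabla\Box f,\nabla f\rangle .
\]

First take $f=\log w$ and $G=|\nabla f|^2$. Then $\Box f=G+\kappa/w$ and $\Delta f\le C-G$. The latter gives $|\ddc f|^2\ge G^2/(2n)-C$. For $Q=G+\sigma$ we obtain
\[
\Box Q\le-\frac{G^2}{2n}+2G^{1/2}|\nabla Q|+CG^{1/2}(1+|\Psi|)+CG+C-|\Psi|^2 .
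\]
Where $Q$ is large, the right-hand side is at most $-Q^2/(4n)+2Q^{1/2}|\nabla Q|$. By Lemma \ref{quad_lem}, $|\nabla w|^2\le Cw^2$ for $t\in[\frac{a+a'}2,b]$. We now restrict to this interval.

Next take $P=R+3|\nabla w|^2+\sigma$. We have $\Box R=|\Ric|^2\le2|\ddc w|^2+C$, and so
\[
\Box P\le-|\ddc w|^2+C|\nabla w|(1+|\Psi|)+C-|\Psi|^2\le-\frac{R^2}{2n}+Cw^2 .
\]
Redefine $Q=P/w^2$. Since $|P-R|\le Cw^2$, we have $R\ge Qw^2/2$ where $Q$ is large. Also $\Box(w^2)=2w\kappa-2|\nabla w|^2\ge-Cw^2$ and $|\nabla(w^2)|\le Cw^2$. So, where $Q$ is large,
\[
\Box Q\le-\frac{Q^2w^2}{8n}+C+CQ+C|\nabla Q|\le-\frac{Q^2}{16n}+CQ^{1/2}|\nabla Q| .
\]
Lemma \ref{quad_lem} gives $R\le Cw^2$ on $[a',b]$. Together with \eqref{chen}, this bounds $|\partial_tw|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit_thm}]
\emph{Step 1: Convergence.} On a compact time interval, let $w_j$ be the function of Lemma \ref{deriv_lem} for $\om_j$. The bound $\om_j\ge ch$ implies $\om_j\le Ce^{w_j}h$, and hence $|dw_j|_h\le Cw_je^{w_j/2}$. So the functions $e^{-w_j}$, and with them $h^n/\om_j^n$, are bounded and locally uniformly Lipschitz in space-time. After passing to a subsequence, $h^n/\om_j^n$ converges locally uniformly to a continuous function $y\ge0$.

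Set $\cM=\{y>0\}$. Its slices increase, by \eqref{chen}. On compact subsets of $\cM$, the metrics $\om_j$ are uniformly equivalent to $h$. Under such a two-sided bound, the interior estimates of Sherman and Weinkove \cite{SW} control all derivatives. So a further subsequence converges locally smoothly on $\cM$ to a solution $\om$ of \eqref{KRF} with $R\ge-n/t$.

\emph{Step 2: If $\la(\Th,x)<t<T$ then $(x,t)\in\cM$.} Let $\phi_j$ be the potential of $\om_j$ near $x$ that starts from $\phi_{j,0}$. By (B) and \eqref{chen}, $\det\om_j(s)\ge c's^n$ for $s\le t$. By (A), the local mass of $\om_j(0)$ is bounded. So Lemma \ref{mass_lem} applies uniformly in $j$. It shows that the psh functions $\phi_j(s)$, $s\le t$, are bounded in $L^1$ near $x$. They are therefore bounded above on a smaller ball.

Pick $r\in(\la(\Th,x),t)$. By \eqref{tangent} and (A),
\[
\det\om_j(r)\le e^n\exp\Big(\frac{\phi_j(r)-\phi_{j,0}}r\Big)\le Ce^{-\phi_0/r}.
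\]
The right-hand side is in $L^p$ near $x$ for some $p>1$. In view of (B), Lemma \ref{MA_lem} gives $\phi_j(x,r)\ge-C$. Now \eqref{tangent}, used between the times $r$ and $t$, bounds $\log\det\om_j(x,t)$ from above. Thus $y(x,t)>0$.

\emph{Step 3: The initial data.} We have $\la(\Th,\cdot)=0$ wherever $\phi_0$ is finite. By Step 2 the slices thus have full measure, and $\log\det\om_j\to\log\det\om$ almost everywhere. Lemma \ref{mass_lem} bounds these functions locally in $L^2$ in space-time, down to $t=0$. So they converge in $L^1$, and
\[
\phi_j(t)\to\phi_0+\int_0^t\log\det\om\qquad\text{in }L^1_{loc}.
\]
Hence $\Th_t=\lim\om_j(t)$ is positive and equals $\om(t)$ on $M_t$. Thus $\om$ is a flow from $\Th$. Lemma \ref{persist_lem} and Step 2 together identify its slices.

\emph{Step 4: Completeness.} Fix $t$, and let $w=\lim w_j$ on $M_t$. Consider a path in $M_t$ of finite $\om(t)$-length. It has finite $h$-length, so it converges to a point $x\in\overline M$. Since $|\nabla\log w|\le C$, the function $w$ is bounded along the path. Equivalently, $y$ is bounded away from zero along it. This excludes $x\in M\setminus M_t$, and under the last hypothesis of the theorem it excludes $x\in\partial M$. So $x\in M_t$, as required.
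\end{proof}

\section{Proofs of the main theorems}\label{proof_sect}

\subsection{Proof of the ordering and uniqueness theorems}\label{uniq_sect}

Setting $s=t$ in Theorem \ref{comp_thm} gives $\psi(t)\le\phi(t)$ on $M_t$. This is Theorem \ref{order_thm}.

If $\om$ and $\ti\om$ are both complete flows from $\Th$, then we may interchange them, and so $\psi(t)=\phi(t)$ almost everywhere. Hence $\Th_t=\ti\Th_t$, and $\om(t)=\ti\om(t)$ on $M_t\cap\ti M_t$, where $\ti M_t$ is the slice of $\ti\om$.

Suppose that $x\in\ti M_t\setminus M_t$. Choose a small ball about $x$ in $\ti M_t$, and a point of $M_t$ in this ball. Follow the segment from that point to $x$ until it first leaves $M_t$. This is a divergent path in $M_t$ of finite $\om(t)$-length, which contradicts completeness. By symmetry, $M_t=\ti M_t$. Together with \eqref{chen} and Lemma \ref{persist_lem}, this proves part (1) of Theorem \ref{main_thm}.

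For part (2), let $\om$ be smooth and complete on $M\times(0,T)$, and fix $b\in(0,T)$. By \eqref{chen}, Lemma \ref{mass_lem} applies in small coordinate balls. So $\log\det\om$ is locally integrable down to $t=0$. Therefore
\[
\om(t)=\om(b)-\ddc\int_t^b\log\det\om(s)\,ds
\]
converges weakly as $t\downarrow0$ to a closed positive current $\Th$, and $\om$ is a flow from $\Th$. Since $M_t=M$ for all $t$, part (1) gives $\la(\Th,\cdot)\equiv0$. So the Lelong numbers of $\Th$ vanish. \qed

\subsection{Proof of the existence theorem}\label{exist_sect}

\emph{Cases (a) and (b).} By uniqueness, a complete flow on the covering domain is invariant under deck transformations. So we may assume that $M$ is the domain itself. We apply Theorem \ref{limit_thm} with $X=\C^n$.

Exhaust $M$ by smooth strictly pseudoconvex domains $N_j=\{\rho_j<0\}\Subset N_{j+1}$, where the defining function $\rho_j$ is strictly psh near $\overline{N_j}$. Set $\hat\om_j=-\ddc\log(-\rho_j)$. By \cite{CY}, this metric is complete and has bounded geometry of every order. Forms that are smooth on $\overline{N_j}$ have all their covariant derivatives bounded with respect to it. Moreover, $\det\hat\om_j=(-\rho_j)^{-n-1}e^{G_j}$ with $G_j\in C^\infty(\overline{N_j})$.

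Let $\Th^j$ be the mollification of $\Th$ at a scale smaller than both $1/j$ and $\operatorname{dist}(N_j,\partial M)$. Set
\[
\om_j(0)=\Th^j+\ep_j\hat\om_j,
\]
where $\ep_j>0$ is so small that $\ep_j|\log(-\rho_j)|\le1/j$ on $N_{j-1}$. Then (A) holds.

We use the following criterion of Lott and Zhang \cite[Theorem 4.1]{LZ}. Let $\om_0$ be a complete K\"ahler metric whose curvature is bounded together with all its covariant derivatives. Suppose that $\om_0-S\Ric(\om_0)+\ddc F$ is uniformly equivalent to $\om_0$, for some function $F$ that is bounded together with all its covariant derivatives. Then the flow from $\om_0$ exists on $[0,S)$. On compact subintervals it has bounded curvature and is uniformly equivalent to $\om_0$.

For $\om_0=\om_j(0)$ and any $S>0$, take $F=S(\log(\hat\om_j^n/\om_0^n)-G_j)$. The form in the criterion is then $\om_0+S(n+1)\hat\om_j$. So $\om_j(t)$ exists for all $t\ge0$.

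To check (B), let $\xi$ be a complex linear function of unit norm. Then $\Box|\nabla\xi|^2\le0$ and $\Box|\xi|^2=-|\nabla\xi|^2$. Both functions are bounded on $N_j$ over finite time intervals, so the usual maximum principle applies. In case (a) it gives $t|\nabla\xi|^2+|\xi|^2\le\sup_M|z|^2$, so $\om_j(t)\ge ct\beta$. In case (b), if $\Th\ge c\beta$, it gives $|\nabla\xi|^2\le1/c$, so $\om_j(t)\ge c\beta$.

For completeness it remains to check that $y\to0$ at $\partial M$ when $M\ne\C^n$. We use a barrier of the kind introduced in \cite{MY}. The function $u=-\log\operatorname{dist}(\cdot,\partial M)$ is continuous and psh. Fix $t>0$, and $c>0$ with $\om_j(t)\ge c\beta$ for all $j$. Put
\[
v=\log\det\om_j(t),\qquad\Phi(u)=\log(1+e^u).
\]
Since $v\to\infty$ at $\partial N_j$, the function $v-\Phi(u)$ attains its minimum $m$ at some $x\in N_j$. If $u(x)\le0$, then $e^m\ge c^n/2$.

Suppose that $u(x)>0$. The smooth function $U=\Phi^{-1}(v-m)$ touches $u$ from above at $x$, so $\ddc U(x)\ge0$. It also touches $-\log|z-z_*|$ from above, where $z_*\in\partial M$ is a nearest point to $x$. So $|\nabla U|^2_\beta=e^{2u}/4$ at $x$. We have $\om_j(t)\le c^{1-n}e^v\beta$, and $\Phi''(u)e^{2u}\ge e^{\Phi(u)}/8$ for $u\ge0$. Hence, at $x$,
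\[
\frac nt\ge-R=\Delta v\ge\Phi''(u)|\nabla U|^2\ge\frac{c^{n-1}}{32}\,e^{-m}.
\]
In both cases $m$ is bounded below independently of $j$. So $y(\cdot,t)\le C\operatorname{dist}(\cdot,\partial M)$, and the limit flow is complete.

We now prove \eqref{decay}, by an argument that applies to any complete flow on $(0,\infty)$ with slices $\{\la(\Th,\cdot)<t\}$. The inequality $\ge$ is in Lemma \ref{persist_lem}. For the reverse inequality, note that $\om(t+\cdot)$ is a complete flow from $\Th_t$. If $s>(\la(\Th,x)-t)_+$, then $x\in M_{t+s}$. The same lemma then gives $\la(\Th_t,x)<s$.

\emph{Case (c).} Write $\Th=h+\ddc\vph_0\ge\gamma h$, with $h$ K\"ahler and $\gamma\in(0,1)$. By Demailly's regularisation theorem (see \cite{BK}), there are smooth functions $\vph_j\downarrow\vph_0$ with $h+\ddc\vph_j\ge\gamma h$. The flows $\om_j$ from these metrics exist for as long as their common cohomology class stays K\"ahler \cite{TZ}, and they satisfy (A).

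The Schwarz lemma gives $\Box\sigma\le K\sigma^2$ for $\sigma=\tr_{\om_j}h$, where $K>0$ depends only on $h$. Hence $\sigma\le2n/\gamma$ for $t\le\gamma/(2nK)$, which is (B) on a short time interval. We conclude by applying Theorem \ref{limit_thm} with $X=M=N_j$. \qed

\subsection{Proof of the theorem on surfaces}

For $n=1$, Definition \ref{flow_def} does not depend on the orientation, and $\la(\mu,x)=\mu(\{x\})/2\pi$. Complete flows lift to $\ti M$, and by uniqueness they descend from it. So we may assume that $M$ is the disc, the sphere or the plane. Since $\{x:\mu(\{x\})\ge2\pi t\}$ is discrete, \eqref{atoms} is equivalent to \eqref{decay}. The disc is therefore covered by Theorem \ref{exist_thm}(a).

\emph{The sphere.} For any complete flow from $\mu$, the measure $\Th_t$ has mass $\mu(S^2)-4\pi t$ by Gauss--Bonnet. By Lemma \ref{persist_lem}, $\Th_t(\{x\})\ge(\mu(\{x\})-2\pi t)_+$. So the area of $\om(t)$, which is positive, is at most $V(t)$. This forces $t<T$.

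If $T>0$, then Lemma \ref{sphere_lem} and Theorem \ref{limit_thm} give a complete flow on $(0,T)$ for which the reverse inequality for the atoms also holds. This proves \eqref{atoms} and the area formula.

\emph{The plane, finite mass.} If $T>0$, take the flow on $S^2=\C\cup\{\infty\}$ from $\mu+2\pi T\delta_\infty$. On $(0,T]$ this measure has the same function $V$ as $\mu$ has on the plane. So the flow exists on $(0,T)$, and its slices omit $\infty$. It is the required flow on $\C$. Its area $V(t)$ tends to $0$ as $t\uparrow T$, so by uniqueness no complete flow from $\mu$ lasts longer.

If $T=0$, then $\mu$ is a multiple, possibly zero, of a single Dirac mass, which we place at the origin. By uniqueness, a complete flow from $\mu$ would be invariant under dilations. The Radon measure $\Th_t$ would then be concentrated at the origin, which is impossible.

\emph{The plane, infinite mass.} Here $T=\infty$. By uniqueness it suffices to construct the flow on $(0,S)$ for each finite $S$. Then \eqref{decay} follows as in Section \ref{exist_sect}.

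On the sphere, set $\mu^j=\mu|_{B_j}+2\pi S\delta_\infty$. Fix $k$ so large that the existence time of $\mu^k$ exceeds $S$. In the notation of Appendix \ref{sphere_sect}, let $\om_j$ and $\om_j'$ be the smooth flows on $S^2$ starting from $e^{s_j\Delta_h}\mu^j$ and $e^{s_j\Delta_h}\mu^k$, for $j\ge k$. We choose $s_j\downarrow0$ so fast that the smoothing changes the potential of $\mu^j$ by at most $1/j$ in $L^1$, and lowers it by at most $1/j$ pointwise. Then $\om_j$ satisfies (A) on $\C$.

The classical maximum principle on $S^2$ gives $\om_j\ge\om_j'$. By Lemma \ref{sphere_lem}, both sequences therefore satisfy (B). Apply Theorem \ref{limit_thm} to $\om_j'$ with $M=S^2$, and to $\om_j$ with $M=\C$, obtaining functions $y'$ and $y$ with $y\le y'$. For $t<S$, the continuous function $y'(\cdot,t)$ vanishes at $\infty$. Hence the limit of $\om_j$ is complete. \qed

\appendix

\section{A local estimate for the Monge--Amp\`ere equation}

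We rely on the following theorem of Ko\l odziej \cite{Kol}. For $q>1$ and $0\le f\in L^q(B_1)$, there is a continuous psh function $v$ on $\overline{B_1}\subset\C^n$ with zero boundary values, $\det\ddc v=f$ in the Bedford--Taylor sense, and $\|v\|_\infty\le C(n,q)\|f\|_{L^q}^{1/n}$. A lower bound on the complex Hessian lets us dispense with boundary values.

\begin{lem}\label{MA_lem}
Let $\phi\le0$ be smooth on $\overline{B_1}$, with $\ddc\phi\ge c\beta$ for some $c>0$. Suppose that $\|\phi\|_{L^1}+\|\det\ddc\phi\|_{L^p}\le L$, where $p>1$. Then $\phi(0)\ge-C(n,p,c,L)$.
\end{lem}

\begin{proof}
Fix $q\in(1,p)$, and set $\gamma=\frac1n(\frac1q-\frac1p)$ and $k=4/\gamma$. Let $x$ maximise $-(1-|z|)^k\phi(z)$. Put $m=-\phi(x)$ and $r=(1-|x|)/2$. Then $-\phi(0)\le(2r)^km\le m$. So we may assume that $r^km\ge1$, and it suffices to bound $m$.

On $B_r(x)$ we have $\phi\ge-2^km$. The function
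\[
u=\phi+\frac m2+\frac{2^km}{r^2}|z-x|^2
\]
is therefore positive on $\partial B_r(x)$, and $u(x)=-m/2$. On $E=\{u<0\}\cap B_r(x)$ we have $\phi<-m/2$, so $|E|\le2L/m$. Moreover $\ddc u\le Cmr^{-2}\ddc\phi$, because $\beta\le\ddc\phi/c$.

Let $v$ be as above for $f=1_E\det\ddc u$. The comparison principle on $E$ gives $u\ge v$ there. By H\"older's inequality,
\[
\frac m2\le C\|f\|_{L^q}^{1/n}\le Cmr^{-2}|E|^\gamma\le Cm^{1+2/k-\gamma}=Cm^{1-\gamma/2}.
\]
This bounds $m$.
\end{proof}

\section{A lower bound on the 2-sphere}\label{sphere_sect}

Let $h$ be the round metric on $S^2$ of area $4\pi$, so that $\Ric(h)=h$. Given a Radon measure $\mu$ on $S^2$, write
\[
\hat\om_t=\Big(\frac{\mu(S^2)}{4\pi}-t\Big)h,\qquad\mu=\hat\om_0+\ddc\vph_0 .
\]
Smoothing by the heat semigroup gives $e^{s\Delta_h}\mu=\hat\om_0+\ddc e^{s\Delta_h}\vph_0$. This is a smooth area form if $\mu\neq0$. Its positivity implies $e^{s\Delta_h}\vph_0\ge\vph_0-s\mu(S^2)/4\pi$. The barrier in the next proof is modelled on one in \cite[Section 2]{DGL2}.

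\begin{lem}\label{sphere_lem}
Suppose that the time $T$ of Theorem \ref{surf_thm} is positive, and let $s_j\downarrow0$. The smooth flows $\om_j$ starting from $e^{s_j\Delta_h}\mu$ satisfy (A) and (B) on $(0,T)$. Every limit flow given by Theorem \ref{limit_thm} satisfies $\Th_r(\{x\})\le(\mu(\{x\})-2\pi r)_+$ for all $x\in S^2$ and $r\in(0,T)$.
\end{lem}

\begin{proof}
The flows exist until time $\mu(S^2)/4\pi\ge T$, and (A) follows from the remarks above. Write
\[
\om_j(t)=e^{v_j(t)}h=\hat\om_t+\ddc\vph_j(t),\qquad\vph_j(t)=e^{s_j\Delta_h}\vph_0+\int_0^tv_j .
\]
Fix $r<T$. Since $V(r)>0$, for every $r'<r$ sufficiently close to $r$ the measure
\[
\nu=\sum_x(\mu(\{x\})-2\pi r')_+\delta_x
\]
has mass less than $\mu(S^2)-4\pi r$. Let $\psi_1$ be the Green potential of $\nu$. The atoms of $\mu-\nu$ have mass at most $2\pi r'$, so $F=e^{(\psi_1-\vph_0)/r}$ lies in $L^p$ for some $p>1$.

Choose $\alpha>0$ so that $\nu+\alpha Fh$ has mass $\mu(S^2)-4\pi r$. Then
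\[
\nu+\alpha Fh=\hat\om_r+\ddc\psi_2,
\]
where $\psi_2-\psi_1$ is continuous. We normalise so that $\psi_2\le\psi_1$.

By \eqref{tangent}, $e^{v_j(r)}\le Ce^{(\vph_j(r)-\vph_0)/r}$. Choose $L$ with $Ce^{-L/r}\le\alpha/2$. On the open set $\{\psi_2-\vph_j(r)>L\}$ we then have $\ddc(\psi_2-\vph_j(r))\ge\frac\alpha2Fh$. So this set cannot contain a maximum point of $\psi_2-\vph_j(r)$, and it must be empty. That is,
\begin{equation}\label{barrier}
\vph_j(r)\ge\psi_2-L .
\end{equation}
Passing to the limit in $j$ and then letting $r'\uparrow r$ gives the assertion about atoms.

To prove (B), fix $t<r$. At all times $\int(v_j)_+h\le\int e^{v_j}h\le\mu(S^2)$, and so $\int\vph_j(t)\,h\le C$. By \eqref{chen},
\[
(r-t)v_j(t)\ge\vph_j(r)-\vph_j(t)-C.
\]
With \eqref{barrier} this gives $\int v_j(t)\,h\ge-C$, and hence $\int\min\{v_j(t),0\}\,h\ge-C$.

Also $\Delta_hv_j=1-Re^{v_j}\le1+e^{v_j}/t$. By Kato's inequality, $\Delta_h\min\{v_j(t),0\}\le1+1/t$ in the sense of distributions. Green's formula now gives $v_j(t)\ge-C$ everywhere, uniformly in $j$. By \eqref{chen}, $\om_j(s)\ge e^{-C}(s/t)h$ for all $s\le t$. Since $t<T$ was arbitrary, (B) follows.
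\end{proof}

\end{document}
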